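# Constant energy flux and anomalous dissipation for the cubic nonlinear Schrödinger equation on $\mathbb T^2$ with smooth forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the forward energy cascade for the defocusing cubic Schrödinger equation on $\mathbb T^2$ with a source and a viscous sink. We construct bounded global solutions whose energy dissipation rate tends to a prescribed positive constant as the viscosity vanishes, while the forces stay bounded in $C^\infty$. In the inviscid limit we obtain a solution that carries a constant, nonzero energy flux to infinite frequency. The solutions are uniformly bounded with $\sigma$ derivatives in the Wiener algebra for every $\sigma<2/3$. We prove that this exponent is sharp: for $\sigma>2/3$ neither anomalous dissipation nor a nonzero limiting flux is possible.

## 1. Introduction

We consider the equation
$$
i\partial_tu+\Delta u-|u|^2u=i\nu\Delta u+f,\qquad x\in\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2, \tag{1.1}
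$$
with viscosity $\nu\ge0$ and force $f(t,x)$. When $\nu=0$ and $f=0$, it conserves the energy
$$E(u)=\int \tfrac12|\nabla u|^2+\tfrac14|u|^4 .$$

Hani [H] describes two ways of asking whether this energy cascades to high frequencies. The first, due to Bourgain [B1], asks for unbounded Sobolev orbits of the unforced equation. Arbitrarily large finite growth was obtained in [CKSTT1, GK]. Unbounded orbits were found in [H] for truncated cubic nonlinearities, and in [HPTV] on $\mathbb R\times\mathbb T^2$. Recently Chen [C] constructed, for each $s>1$, a solution on $\mathbb T^2$ whose $H^s$ norm tends to infinity.

The second comes from the theory of weak turbulence [ZLF]. Energy is injected at large scales and removed at very small ones. In between, one expects a power-law spectrum carrying a flux that depends neither on the scale nor on the strength of the sink. The rigorous results closest to this picture concern other objects or regimes:

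- the wave kinetic equation and its derivation [CDG, DH];
- shell models [CF];
- forces that vanish together with the viscosity [KS].

To our knowledge, no constant-flux state was known for (1.1) itself with smooth forcing. In this paper we construct such states and determine how regular they can be.

### 1.1. Anomalous dissipation

Smooth solutions of (1.1) satisfy
$$
\frac{d}{dt}E(u)=\mathcal W(u,f)-\nu\|\Delta u\|_{L^2}^2-\nu\,\mathrm{Re}\int\nabla(|u|^2u)\cdot\nabla\bar u, \tag{1.2}
$$
where
$$\mathcal W(u,f)=\mathrm{Im}\int \big(-\Delta f\,\bar u+f|u|^2\bar u\big)$$
is the power supplied by the force. The last integral in (1.2) has nonnegative real part. We measure regularity in the Wiener scale
$$\|u\|_{A^\sigma}=\sum_n\langle n\rangle^\sigma|\widehat u(n)|,$$
which controls both $H^\sigma$ and $C^\sigma$.

If $u$ is bounded and $f$ is bounded in $C^\infty$, the force supplies a power $O(N^{-m})$, for every $m$, to the frequencies above $N$. Any dissipation that survives the limit $\nu\to0$ must therefore be fed by a nonlinear cascade through unboundedly many scales.

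**Theorem 1.1.** *Let $\varepsilon>0$. For all sufficiently small $\nu>0$ there are smooth functions $u_\nu,f_\nu$ on $\mathbb R\times\mathbb T^2$ that solve (1.1) and have the following properties.*

1. *Every space-time derivative of $f_\nu$ is bounded on $\mathbb R\times\mathbb T^2$, uniformly in $\nu$.*
2. *For every $\sigma<2/3$, $\ \sup_{\nu,t}\|u_\nu(t)\|_{A^\sigma}<\infty$.*
3. *As $\nu\to0$, $\ \nu\|\Delta u_\nu(t)\|_{L^2}^2\to\varepsilon$ uniformly in $t\in\mathbb R$.*
4. *There is $N_\nu=\nu^{-3/8+o(1)}$ such that, for $1\ll N\le N_\nu$,*
$$\sum_{N\le|n|<2N}|\widehat u_\nu(t,n)|=N^{-2/3+o(1)},$$
*where the last $o(1)$ tends to zero as $N\to\infty$, uniformly in $t$ and $\nu$.*

The exponent $2/3$ plays the role that Onsager's exponent $1/3$ plays for the Euler equations.

**Theorem 1.2.** *Let $2/3<\sigma\le1$. Let $u$ solve (1.1) for $t\ge0$, with $\|u(t)\|_{A^\sigma}+\|f(t)\|_{A^2}\le M$ for all $t$.*

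1. *If $0<\nu\le1$ and $u$ is smooth, then*
$$\limsup_{T\to\infty}\frac1T\int_0^T\nu\|\Delta u\|_{L^2}^2\,dt\lesssim_{M,\sigma}\nu^{\frac{3\sigma-2}{6\sigma}} .$$
2. *If $\nu=0$, then $\frac1T\int_0^T\mathcal W(u,f)\,dt\to0$ as $T\to\infty$.*

### 1.2. Constant flux without viscosity

Let $u_{\le N}$ be the projection of $u$ to the frequencies $|n|\le N$. When $\nu=0$, the energy flux through the scale $N$ is defined by
$$
\frac{d}{dt}E(u_{\le N})=\mathcal W(u_{\le N},f_{\le N})-\mathrm{Flux}_N .
$$
Write $\langle\cdot\rangle_t$ for the time average over $[0,T]$ as $T\to\infty$.

**Corollary 1.3.** *There are a force $f$, bounded with all its derivatives, and a solution $u$ of (1.1) on $\mathbb R\times\mathbb T^2$ with $\nu=0$, bounded in $A^\sigma$ for every $\sigma<2/3$, such that*
$$\lim_{N\to\infty}\langle \mathrm{Flux}_N\rangle_t=\langle\mathcal W(u,f)\rangle_t>0 .$$

Some comments on the scope of these results are needed.

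- The force in Theorem 1.1 is built together with the solution and depends on $\nu$. This is also true of the Navier–Stokes constructions [BD, BCCDS], where the forces are uniformly controlled only in spaces of finite regularity.
- The solutions are phase coherent. We claim nothing about typical forces, and $2/3$ is not the exponent predicted by kinetic theory.
- We do not settle two questions about the unforced equation that are left open by [H, C]: unbounded orbits for $C^\infty$ data, and genericity of unbounded orbits for $s>1$.

### 1.3. The mechanism and its sources

The energy travels through generations of frequencies, as in [CKSTT1, H]. Each generation is a square, close to $1+i$ times the previous one. Two adjacent vertices produce a vertex of the next generation. The fourth wave in this interaction is a *harmonic* of much lower frequency, which is maintained by the force.

The use of a low-frequency harmonic as the fourth vertex of a rectangle, with a separate harmonic for each triangle, appears in [C]. Related linear mechanisms appear in [B2, Ch]. The leading-order flux balance is that of the dyadic model [DN, CF]. The proof of Theorem 1.2 uses a modified energy in the manner of the $I$-method [CKSTT2].

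The main difficulty is the smoothness of the force. At frequency $N$ the equation must be solved with error $O(N^{-m})$ for every $m$, although the solution has size $N^{-2/3}$ there. Two ideas make this possible.

1. We displace the frequencies at random, by amounts smaller than any power of $N$. Avoiding resonances by a generic choice of sites is classical [PP]. Here it has to work to all orders, and it does because only subpolynomially many interactions matter.
2. The low modes perturb a high mode at a rate much larger than the rate of the cascade. We therefore prescribe the mass in a whole ball of frequencies, on which these perturbations almost cancel.

The paper is organized as follows. Section 2 constructs the frequency set and reduces the problem to a finite-dimensional one. Section 3 proves Theorem 1.1 assuming a flux lemma, which is proved in Section 4. Section 5 proves Theorem 1.2 and Corollary 1.3.

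We use normalized measure on $\mathbb T^2$ and identify $\mathbb Z^2$ with $\mathbb Z[i]$. In Sections 2–4, $j_0$ is a large integer depending only on $\varepsilon$. Constants may depend on $\varepsilon$, but never on $\nu$. They do not depend on $j_0$ until it is fixed in §3.1. Exponents in expressions $j^C$ are absolute, and $o(\cdot)$ refers to $j\to\infty$.

## 2. The frequency set and a finite reduction

For $j\ge j_0$ put
$$
N_j=2^{j/2},\quad H_j=e^{-j^{9/10}},\quad B_j=(2^jH_j)^{-1/3},\quad R_j=e^{\sqrt j},\quad \delta_j=e^{-\sqrt j/4}.
$$
Thus $B_j=N_j^{-2/3+o(1)}$ and $2^jH_jB_j^3=1$. The main modes will have amplitude about $B_j$, and the harmonics at most about $H_j$.

### 2.1. Generations and harmonics

A *site* is a pair $\alpha=(j,l)$ with $j\ge j_0$ and $l\in\mathbb Z/4\mathbb Z$. Its *generation* is $j(\alpha)=j$. Set
$$
z_\alpha=i^l(1+i)^j,\qquad \tau_\alpha=2^{-\lfloor j/2\rfloor}iz_\alpha,\qquad k_\alpha=z_\alpha+t_\alpha\tau_\alpha ,
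$$
where the integers $1\le t_\alpha\le \exp(j^{4/5})$ will be chosen in Proposition 2.2. Note that $\tau_\alpha\in\mathbb Z[i]$, $\tau_\alpha\perp z_\alpha$ and $|\tau_\alpha|^2\in\{1,2\}$. Our frequency set is $\Lambda=\{k_\alpha\}$.

If $j>j_0$, the *parents* of $\alpha$ are $\alpha'=(j-1,l)$ and $\alpha''=(j-1,l+1)$. They satisfy $z_\alpha=z_{\alpha'}+z_{\alpha''}$. Every site has two children.

Let $\Gamma$ be the free abelian group with basis $(e_\alpha)$. For $\gamma\in\Gamma$ define the additive maps
$$
n(\gamma)=\sum\gamma_\alpha k_\alpha,\quad T(\gamma)=\sum\gamma_\alpha|k_\alpha|^2,\quad \zeta(\gamma)=\sum\gamma_\alpha z_\alpha,\quad \xi(\gamma)=\sum\gamma_\alpha|z_\alpha|^2,
$$
and set
$$
\Omega(\gamma)=T(\gamma)-|n(\gamma)|^2,\qquad \lambda(\gamma)=1+|n(\gamma)|+|T(\gamma)|^{1/2}.
$$
Let $\operatorname{top}(\gamma)$ be the largest generation in the support of $\gamma$, with $\operatorname{top}(0)=0$. Then $\lambda(\gamma)\lesssim(1+|\gamma|_1)N_{\operatorname{top}(\gamma)}$.

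For $j(\alpha)>j_0$, the *harmonic* of $\alpha$ is
$$h_\alpha=e_{\alpha'}+e_{\alpha''}-e_\alpha .$$
Both $\zeta$ and $\xi$ vanish on $h_\alpha$. Hence $\lambda(h_\alpha)\lesssim\exp(j(\alpha)^{4/5})$.

### 2.2. Words and their cost

We call $\pm e_\alpha$ a *main letter* and $\pm h_\alpha$ a *harmonic letter*, both of generation $j=j(\alpha)$. Their *costs* are $-\log(j^2B_j)$ and $-\log(j^2H_j)$ respectively. Each cost lies between $\frac12j^{9/10}$ and $j$.

A *word* is a finite list of letters. It represents their sum, and its cost is the sum of their costs. Let $\kappa(\gamma)$ be the least cost of a word representing $\gamma$. The function $\kappa$ is even and subadditive, and
$$
|\gamma|_1\le\kappa(\gamma),\qquad \operatorname{top}(\gamma)^{9/10}\le2\kappa(\gamma),\qquad \langle n(\gamma)\rangle^\sigma\lesssim_\sigma e^{\kappa(\gamma)}\quad(\sigma<2/3). \tag{2.1}
$$
For the last bound, choose $\sigma<\sigma'<2/3$ with $\sigma'>0$. Every letter $\ell$ satisfies $|n(\ell)|^{\sigma'}\lesssim e^{\mathrm{cost}(\ell)}$, so $|n(\gamma)|\lesssim\kappa(\gamma) e^{\kappa(\gamma)/\sigma'}$.

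Define the subgroup of *slow modes* and its truncation by
$$
Z_j=\{\rho:\ n(\rho)=0,\ \operatorname{top}(\rho)\le j^{4/5}\},\qquad Z_j^*=\{\rho\in Z_j:\ \kappa(\rho)\le2j^{11/10}\}.
$$
We call $e_\alpha+Z_{j(\alpha)}$ a *main coset* and $h_\alpha+Z_{j(\alpha)}$ a *harmonic coset*. These cosets are pairwise disjoint.

**Lemma 2.1.** *Let $N=N_j$, and let $\gamma$ be represented by a word of cost at most $3j^{11/10}$.*

*(a) The word has at most $j^2$ letters, and $|n(\gamma)-\zeta(\gamma)|+|T(\gamma)-\xi(\gamma)|\le N^{o(1)}$. If $\gamma$ lies in a harmonic coset, then $\lambda(\gamma)\le N^{o(1)}$. If $\gamma=e_\beta+\rho$ lies in the main coset of $\beta$, then $|\zeta(\rho)|+|\xi(\rho)|+|\Omega(\gamma)|\le N^{o(1)}$.*

*(b) If $\lambda(\gamma)\ge M\ge N^{1/2}$, then the word contains a main letter of some generation $g$ with $N_g\ge j^{-3}M$. Moreover $\operatorname{top}(\gamma)\ge j/3$.*

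*(c) If $\gamma\in Z_j$, there is an integer $g\in(j^{4/5},2j^{4/5})$ that is not the generation of any letter of the word. The letters of generation above $g$ sum to $0$, and the others sum to $\gamma$.*

*Proof.* (a) The bound on the number of letters is clear. Every letter has generation $O(j^{11/9})$, so every $t_\alpha$ involved is at most $\exp(Cj^{44/45})=N^{o(1)}$. If $\gamma$ lies in one of the cosets, its slow part $\rho$ has $\operatorname{top}(\rho)\lesssim j^{44/45}$ and $|\rho|_1\le|\gamma|_1$. Also $\Omega(e_\beta+\rho)=T(\rho)$. All the claims follow.

(b) Only main letters contribute to $\zeta$ and $\xi$. So (a) gives $\lambda(\gamma)\lesssim j^2\max N_g+N^{o(1)}$, with the maximum taken over the main letters. The last claim follows from $\lambda(\gamma)\lesssim j^2N_{\operatorname{top}(\gamma)}$.

(c) At most $6j^{11/10-18/25}=6j^{19/50}$ letters have generation above $j^{4/5}$, so such a $g$ exists. Letters of generation above $g$ are supported in generations $\ge g$. The other letters, and $\gamma$ itself, are supported in generations $<g$. ∎

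### 2.3. Construction of $\Lambda$

We say that $\gamma\ne0$ is *light* if $\kappa(\gamma)\le\operatorname{top}(\gamma)^{11/10}$, and *heavy* otherwise.

**Proposition 2.2.** *If $j_0$ is large, the $t_\alpha$ can be chosen so that every light $\gamma$ either lies in a main coset or satisfies $|\Omega(\gamma)|\ge R_{\operatorname{top}(\gamma)}$.*

*Proof.* We first count words. For $s>0$, the number of $\gamma$ with $\kappa(\gamma)\le W$ is at most
$$
e^{sW}\prod_{j\ge1}\big(1-e^{-sj^{9/10}/2}\big)^{-16}\le\exp\big(sW+Cs^{-10/9}\big).
$$
Take $W=j^{11/10}$ and $s=W^{-9/19}$. We find that there are at most $\exp(Cj^{11/19})$ light elements with $\operatorname{top}(\gamma)=j$. Which elements are light does not depend on the $t_\alpha$.

Choose the $t_\alpha$ independently and uniformly in their ranges. Fix a light $\gamma$ with $\operatorname{top}(\gamma)=j$. Write $\gamma=\gamma^++\gamma^-$, where $\gamma^-$ is the part supported in generations $\le j^{4/5}$, and condition on the $t_\beta$ of those generations. Then $\Omega(\gamma)$ is an integer polynomial of degree at most two in the remaining $t_\beta$. Each of these takes at least $\frac12\exp(j^{16/25})$ values.

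*Case 1: the polynomial is not constant.* A nonzero polynomial of degree at most two, in independent variables each uniform on at least $S$ values, vanishes with probability at most $2/S$ (the Schwartz–Zippel lemma). Hence $|\Omega(\gamma)|<R_j$ has probability $O(R_j\exp(-j^{16/25}))$.

*Case 2: the polynomial is constant.* The coefficient of $t_\beta^2$ is $(\gamma_\beta-\gamma_\beta^2)|\tau_\beta|^2$, so $\gamma^+$ is a sum of distinct basis vectors. The mixed coefficients show that the corresponding $\tau_\beta$ are pairwise orthogonal, so there are at most two of them. One belongs to a site $\alpha$ of generation $j$.

Put $n^-=n(\gamma^-)$, and note that $|n^-|^2+|T(\gamma^-)|\le N_j^{o(1)}$. If $\gamma^+=e_\alpha+e_\beta$, the coefficient of $t_\beta$ is $-2\tau_\beta\cdot(z_\alpha+n^-)$. This is nonzero because $\tau_\beta$ is parallel to $z_\alpha$, a contradiction.

Thus $\gamma^+=e_\alpha$, and the coefficient of $t_\alpha$ gives $\tau_\alpha\cdot n^-=0$. If $n^-=0$, then $\gamma\in e_\alpha+Z_j$. Otherwise $n^-$ is a nonzero integer vector parallel to $z_\alpha$, and
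$$
|\Omega(\gamma)|=\big|T(\gamma^-)-|n^-|^2-2z_\alpha\cdot n^-\big|\ge N_j\ge R_j .
$$

The probability that the conclusion fails is therefore at most
$$C\sum_{j\ge j_0}\exp\big(Cj^{11/19}+j^{1/2}-j^{16/25}\big).$$
Since $11/19<16/25$, this is less than one for large $j_0$. ∎

### 2.4. The ansatz

Let $S_J=4\sum_{j=j_0}^J4^jB_j^2$, and note that $S_{J+1}\le4S_J$. Given a small $\nu$, let $J$ be the largest integer with $\nu S_J\le1$, and define $a>0$ by
$$
\nu a^2S_J=\varepsilon. \tag{2.2}
$$
Then $\varepsilon\le a^2\le4\varepsilon$ and $N_J=\nu^{-3/8+o(1)}$ as $\nu\to0$. From now on all sites have generation at most $J$, and all modes $\gamma$ have $\operatorname{top}(\gamma)\le J$. The cost $\kappa$ is unchanged.

Introduce one angle $\theta_\alpha$ for each site, and let $\chi_\gamma=e^{i(n(\gamma)\cdot x-\gamma\cdot\theta)}$. For $F=\sum F_\gamma\chi_\gamma$ put
$$
\|F\|=\sum e^{\kappa(\gamma)}|F_\gamma|,\qquad \|F\|'=\sum e^{\kappa(\gamma)/2}|F_\gamma|.
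$$
Both are algebra norms, invariant under conjugation. We use the following operations.

- $\Pi_j$ and $\Pi_j^*$ are the projections onto the modes in $Z_j$ and $Z_j^*$. They include an average in $x$, and they commute with $\mathrm{Re}$ and $\mathrm{Im}$.
- $F_{[\alpha]}=\sum_{\rho\in Z_{j(\alpha)}}F_{e_\alpha+\rho}\,\chi_\rho$.
- $P_\alpha$ is the projection onto the modes with $|n(\gamma)-k_\alpha|\le N_{j(\alpha)}^{9/10}$. This ball contains no other point of $\Lambda$.

Let $\mathcal S$ be the finite set of light modes that lie in no main or harmonic coset. By Proposition 2.2, $|\Omega(\gamma)|\ge R_{\operatorname{top}(\gamma)}$ on $\mathcal S$.

Our unknowns are $v=\sum_{\gamma\in\mathcal S}v_\gamma\chi_\gamma$ and real functions $s_\alpha,\mu_\alpha,y_\alpha$ with modes in $Z^*_{j(\alpha)}$. The unknown $y_\alpha$ is present only for $j(\alpha)>j_0$. Writing $j=j(\alpha)$, set
$$
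b_\alpha=aB_j(1+s_\alpha),\qquad c_\alpha=\frac{y_\alpha}{2^{j+1}a^3B_jB_{j-1}^2},
$$
$$
U=\sum_\alpha b_\alpha\chi_{e_\alpha}-i\sum_{j(\alpha)>j_0}c_\alpha\chi_{h_\alpha}+v .
$$

Let $\mathcal K$ be the compact convex set defined by
$$
\|s_\alpha\|\le\delta_j,\quad \|\mu_\alpha\|\le j^{K},\quad \|y_\alpha\|\le\varepsilon,\quad \|v\|_*:=\sum_{\gamma\in\mathcal S}|\Omega(\gamma)|^{2/3}e^{\kappa(\gamma)}|v_\gamma|\le1 .
$$
Here $K$ is the absolute constant of Lemma 3.1 below. On $\mathcal K$ we have $\|c_\alpha\|\lesssim H_j$. So for large $j_0$,
$$
\|U\|\le C\sum_{j\ge j_0}j^{-2}+R_{j_0}^{-2/3}\le1. \tag{2.3}
$$

Let $\theta(t)$ be any solution of $\dot\theta_\alpha=|k_\alpha|^2+\mu_\alpha(\theta)$, and let $\mathcal D$ denote differentiation along this flow. Then $u(t,x)=U(x,\theta(t))$ solves (1.1) with the force $f(x,\theta(t))$, where
$$
f:=i\mathcal DU+\Delta U-i\nu\Delta U-|U|^2U .
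$$
Since $\mu_\beta$ does not depend on $\theta_\beta$, we have
$$
(i\mathcal DF)_\gamma=T(\gamma)F_\gamma+\sum_\beta\gamma_\beta(\mu_\beta F)_\gamma. \tag{2.4}
$$
In particular, $\mathcal D$ commutes with $P_\alpha$, with $\Pi_j$, and with the projection onto each main coset. Furthermore,
$$
f_\gamma=\big(\Omega(\gamma)+i\nu|n(\gamma)|^2\big)U_\gamma+\sum_\beta\gamma_\beta(\mu_\beta U)_\gamma-(|U|^2U)_\gamma. \tag{2.5}
$$
It remains to choose the unknowns so that $f$ is smooth uniformly in $\nu$.

## 3. Anomalous dissipation

Put $w_\alpha=P_\alpha U$. The slow part of the net mass flux into the ball around $k_\alpha$ is
$$
\mathcal F_\alpha=\Pi_{j(\alpha)}^*\Big(\mathrm{Im}\big(|U|^2U\,\overline{w_\alpha}\big)-\nu|\nabla w_\alpha|^2\Big).
$$
The next lemma says that this flux is given by the dyadic model, up to summable errors.

**Lemma 3.1 (Flux lemma).** *There is an absolute constant $K$ such that the following holds for large $j_0$, uniformly on $\mathcal K$. For every site $\alpha$, with $j=j(\alpha)$,*
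$$
\big\|\Pi_j^*(|U|^2U)_{[\alpha]}\big\|\le j^{K-1}B_j, \tag{3.1}
$$
$$
\big\|\Pi_j^*(|w_\alpha|^2-b_\alpha^2)\big\|=o(\delta_j)B_j^2. \tag{3.2}
$$
*If $j>j_0$, then also*
$$
\Big\|2^j\mathcal F_\alpha-y_\alpha+\frac12\sum_\eta\Pi_j^*y_\eta+\nu a^24^jB_j^2\Big\|\lesssim\delta_j. \tag{3.3}
$$
*Here $\eta$ runs over the children of $\alpha$, and the sum is empty when $j=J$.*

We now prove Theorem 1.1 assuming this lemma.

### 3.1. Choice of the unknowns

We claim that some point of $\mathcal K$ satisfies the following four conditions, where $j=j(\alpha)$:
$$
f_\gamma=0\quad(\gamma\in\mathcal S),\qquad\qquad \Pi_j^*|w_\alpha|^2=a^2B_j^2, \tag{3.4}
$$
$$
\Pi_j^*\big(\mu_\alpha b_\alpha-\mathrm{Re}(|U|^2U)_{[\alpha]}\big)=0,\qquad\qquad \mathcal F_\alpha=0\quad(j>j_0). \tag{3.5}
$$

Define a continuous map on $\mathcal K$ by
$$
\tilde v_\gamma=\frac{(|U|^2U)_\gamma-\sum_\beta\gamma_\beta(\mu_\beta U)_\gamma}{\Omega(\gamma)+i\nu|n(\gamma)|^2},
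$$
$$
\tilde s_\alpha=-\frac12\Pi_j^*\Big(s_\alpha^2+\frac{|w_\alpha|^2-b_\alpha^2}{a^2B_j^2}\Big),\qquad
\tilde\mu_\alpha=\Pi_j^*\Big(\frac{\mathrm{Re}(|U|^2U)_{[\alpha]}}{aB_j}-\mu_\alpha s_\alpha\Big),
$$
and, recursively downwards from $j=J$,
$$
\tilde y_\alpha=\frac12\sum_\eta\Pi_j^*\tilde y_\eta-\Big(2^j\mathcal F_\alpha-y_\alpha+\frac12\sum_\eta\Pi_j^*y_\eta\Big).
$$
Its fixed points satisfy (3.4) and (3.5). We check that it preserves $\mathcal K$ when $j_0$ is large.

If $\gamma\in\mathcal S$ and $\gamma_\beta\ne0$, then $\operatorname{top}(\gamma)\ge j(\beta)$ and $|\gamma_\beta|\le\operatorname{top}(\gamma)^{11/10}$. So (2.3) gives
$$
\|\tilde v\|_*\le R_{j_0}^{-1/3}+\sum_\beta j(\beta)^K\sup_{j\ge j(\beta)}j^{11/10}R_j^{-1/3}\le1 .
$$
By (3.2), $\|\tilde s_\alpha\|=o(\delta_j)$. By (3.1), $\|\tilde\mu_\alpha\|\le a^{-1}j^{K-1}+j^K\delta_j\le j^K$. Finally, (3.3) and (2.2) give
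$$
\|\tilde y_\alpha\|\le\sum_{g=j}^J\big(\nu a^24^gB_g^2+C\delta_g\big)\le\frac\varepsilon4+C\sum_{g\ge j_0}\delta_g\le\varepsilon .
$$
Brouwer's theorem proves the claim. We now fix $j_0$ and a solution of (3.4)–(3.5). Property (2) of the theorem follows at once from (2.1) and (2.3).

### 3.2. The force outside the main cosets

Let $f^\flat$ be the part of $f$ outside the main cosets. By (3.4), each of its modes is zero, heavy, or in a harmonic coset. In all three cases
$$
\lambda(\gamma)\le\exp\big(C\kappa(\gamma)^{10/11}\big). \tag{3.6}
$$
Indeed, a heavy mode has $\operatorname{top}(\gamma)<\kappa(\gamma)^{10/11}$. A mode in a harmonic coset of generation $j$ has $\lambda(\gamma)\lesssim\kappa(\gamma)\exp(j^{4/5})$, and $j^{4/5}\lesssim\kappa(\gamma)^{8/9}$ by (2.1).

In (2.5), the first factor is $O(\lambda(\gamma)^2)$. In the second term, $|\gamma_\beta|\le\kappa(\gamma)$, and $\gamma_\beta\neq0$ forces $\kappa(\gamma)\ge\frac12j(\beta)^{9/10}$. Together with (2.3) and (3.6), this gives
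$$
\sum_\gamma e^{3\kappa(\gamma)/4}|f^\flat_\gamma|\lesssim1. \tag{3.7}
$$

### 3.3. The force on the main cosets

Let $g_\alpha=f_{[\alpha]}$, so that
$$
g_\alpha=i\mathcal Db_\alpha+\mu_\alpha b_\alpha+i\nu|k_\alpha|^2b_\alpha-(|U|^2U)_{[\alpha]} .
$$
For $j=j_0$ we have $Z_j=\{0\}$, and $g_\alpha$ is a constant bounded uniformly in $\nu$. These four modes are where the energy is injected. For $j>j_0$ we claim that
$$
\|g_\alpha\|'\lesssim\exp(-cj^{11/10}). \tag{3.8}
$$

Suppose $F$ has modes only in $Z_j\setminus Z_j^*$. Each such mode has $\kappa(\rho)>2j^{11/10}$, and $\mathcal D$ multiplies $\chi_\rho$ by a function of norm $O(2^j|\rho|_1)$. Therefore
$$
\|F\|'+\|\mathcal DF\|'\lesssim2^j\exp\big(-\tfrac12j^{11/10}\big)\|F\|. \tag{3.9}
$$

*The real part.* By (3.5), $\mathrm{Re}\,g_\alpha$ has modes only in $Z_j\setminus Z_j^*$. Since $\kappa(\rho)\le\kappa(e_\alpha+\rho)+j$, we have $\|\mathrm{Re}\,g_\alpha\|\lesssim e^j$. So (3.9) gives (3.8) for the real part.

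*The imaginary part.* Multiply the definition of $f$ by $\overline{w_\alpha}$, take imaginary parts, and apply $\Pi_j$. Since $P_\alpha f=g_\alpha\chi_{e_\alpha}+P_\alpha f^\flat$, we obtain
$$
b_\alpha\,\mathrm{Im}\,g_\alpha=\tfrac12\mathcal D\,\Pi_j|w_\alpha|^2-\Pi_j\Big(\mathrm{Im}\big(|U|^2U\overline{w_\alpha}\big)-\nu|\nabla w_\alpha|^2\Big)-\Pi_j\,\mathrm{Im}\big(P_\alpha f^\flat\cdot\overline{w_\alpha}\big).
$$

By (3.4), $\Pi_j|w_\alpha|^2$ is a constant plus a function with modes in $Z_j\setminus Z_j^*$. By (3.5), the second term also has modes only in this set. Both functions have norm $O(2^j)$, so (3.9) controls the first two terms.

Every mode of $P_\alpha f^\flat$ has $\lambda\ge N_j/2$, and hence $\kappa\gtrsim j^{11/10}$ by (3.6). So (3.7) gives $\|P_\alpha f^\flat\|'\lesssim\exp(-cj^{11/10})$. Finally, $\|1/b_\alpha\|\lesssim B_j^{-1}\le2^j$ by a Neumann series. This proves (3.8).

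### 3.4. Uniform smoothness

The weight $\Theta(\gamma)=\lambda(\gamma)\exp(\kappa(\gamma)^{10/11})$ is submultiplicative. Let $\|F\|_{(m)}=\sum\Theta(\gamma)^m|F_\gamma|$. For $\rho\in Z_j$ we have
$$\Theta(\rho)^m\lesssim_m\exp(C_mj^{4/5})\,e^{\kappa(\rho)/2}.$$
Combined with (3.8) and the bound on $\mu_\beta$, this gives
$$
\|g_\alpha\chi_{e_\alpha}\|_{(m)}\lesssim_m\exp\big(C_mj(\alpha)-cj(\alpha)^{11/10}\big),\qquad \|\mu_\beta\|_{(m)}\lesssim_m\exp\big(C_mj(\beta)^{4/5}\big).
$$
The first bound, together with (3.6) and (3.7), shows that $\|f\|_{(m)}\lesssim_m1$ for every $m$.

If $\gamma_\beta\ne0$, then $\kappa(\gamma)^{10/11}\ge\frac12j(\beta)^{9/11}$. Since $9/11>4/5$, the second bound gives $\|\mu_\beta\|_{(m)}\lesssim_m\Theta(\gamma)$. Now
$$\mathcal D\chi_\gamma=-i\Big(T(\gamma)+\sum_\beta\gamma_\beta\mu_\beta\Big)\chi_\gamma,$$
so $\|\mathcal DF\|_{(m)}\lesssim_m\|F\|_{(m+2)}$. Spatial derivatives obey the same estimate. This proves property (1).

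### 3.5. Dissipation and spectrum

Let $\gamma\in\mathcal S$ and $j=\operatorname{top}(\gamma)$. We claim that
$$|n(\gamma)|^2e^{-\kappa(\gamma)}\le j^C2^jB_j .$$
This is clear if $|n(\gamma)|\le N_j^{1/2}$. Otherwise it follows from Lemma 2.1(b), because $|n(\gamma)|\lesssim j^2N_j$, the quantity $g^2B_g$ decreases in $g$, and $2^gB_g$ increases. Hence
$$
\|\Delta v\|_{L^\infty}\le\max_{j\le J}\,j^CR_j^{-2/3}2^jB_j=o(2^JB_J)=o(\nu^{-1/2})\qquad(\nu\to0).
$$
The harmonics contribute $O(1)$ to $\Delta U$. The main modes contribute
$$
\nu\sum_\alpha|k_\alpha|^4b_\alpha^2=4\nu a^2\sum_{j=j_0}^J4^jB_j^2\big(1+O(\delta_j)\big)
$$
to $\nu\|\Delta u\|_{L^2}^2$. By (2.2) this tends to $\varepsilon$, uniformly in $\theta$. This proves property (3).

For property (4), take $N_\nu=N_J$. The upper bound follows from property (2). For the lower bound, consider the modes with $n(\gamma)=k_\alpha$ outside the main coset of $\alpha$.

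- Those with $\kappa(\gamma)>3j^{11/10}$ contribute at most $\exp(-3j^{11/10})$.
- The others lie in $\mathcal S$ and contribute at most $j^CB_jR_{j/3}^{-2/3}$, by Lemma 2.1.

Thus $|\widehat u(t,k_\alpha)|\ge aB_j/2$ for large $j$. Each shell in (4) contains some $k_\alpha$, and the proof of Theorem 1.1 is complete. ∎

## 4. Proof of the flux lemma

Fix $\alpha$, and write $j=j(\alpha)$ and $N=N_j$.

### 4.1. Proof of (3.1)

Let $\rho\in Z_j^*$. It suffices to show that
$$
\kappa(e_\alpha+\rho)\ge\kappa(\rho)+\log(1/B_j)-C\log j .
$$
Append the letter $-e_\alpha$ to an optimal word for $e_\alpha+\rho$. The result represents $\rho$. If its cost is at least $\kappa(\rho)+j^{11/10}$, the inequality is immediate.

Otherwise Lemma 2.1 applies. By part (c), the letters of low generation already cost at least $\kappa(\rho)$. By part (b), the original word also contains a main letter of generation at least $j-C\log j$. That letter costs at least $\log(1/B_j)-C\log j$, which proves the inequality.

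### 4.2. A general estimate

The remaining expressions are sums over pairs or quadruples $(\gamma_1,\dots,\gamma_r)$ of modes of $U$ whose alternating sum $\rho$ belongs to $Z_j^*$. Define
$$
X=\sum_i\kappa(\gamma_i)-\kappa(\rho),\qquad G=\min\big(\{1\}\cup\{|\Omega(\gamma_i)|^{-2/3}:\gamma_i\in\mathcal S\}\big).
$$
Since $\|U\|\le1$ and $\|v\|_*\le1$, any family of tuples contributes at most $C\sup(e^{-X}G)$ to the norm.

Tuples with $X\ge j^{11/10}$ are negligible in all the estimates below. For the other tuples, choose optimal words for the $\gamma_i$ and concatenate them, with alternating signs. The resulting word has cost less than $3j^{11/10}$, so Lemma 2.1 applies to it and to each of its pieces. Call a letter *high* if its generation exceeds the integer $g$ of Lemma 2.1(c). We shall use three facts.

- **(F1)** The high letters sum to zero, and their total cost is at most $X$.
- **(F2)** A main letter with $N_g\ge j^{-C}N$ contributes a factor at most $j^{C'}B_j$ to $e^{-X}$. One with $N_g\ge N^{p-o(1)}$, where $p\ge1/2$, contributes at most $N^{-2p/3+o(1)}$.
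- **(F3)** A mode $\gamma_i$ with $\lambda(\gamma_i)\ge N^{1/2}$ lies in a main coset or in $\mathcal S$. In the second case $G\le R_{j/3}^{-2/3}$, and $j^CR_{j/3}^{-2/3}=o(\delta_j)$.

### 4.3. Proof of (3.2) and the viscous term

Consider a pair of modes of $w_\alpha$ with $\gamma_1-\gamma_2\in Z_j^*$. If one lies in the main coset of $\alpha$, so does the other. These pairs give $\Pi_j^*b_\alpha^2$.

For any other pair, Lemma 2.1(b) and (F2) give $e^{-X}\le j^CB_j^2$, and (F3) applies with $\gamma_1\in\mathcal S$. This proves (3.2).

The same argument applies to $|\nabla w_\alpha|^2$, with an extra factor $O(2^j)$. Since $|k_\alpha|^2=2^j+N^{o(1)}$, $\|s_\alpha\|\le\delta_j$ and $\nu4^jB_j^2\le1$, we obtain
$$
\big\|2^j\nu\,\Pi_j^*|\nabla w_\alpha|^2-\nu a^24^jB_j^2\big\|\lesssim\delta_j. \tag{4.1}
$$

It remains to evaluate $\Pi_j^*\,\mathrm{Im}(|U|^2U\overline{w_\alpha})$ with error $O(2^{-j}\delta_j)$. Note that $2^{-j}=N^{-2}$. Split $U=U_<+U_>$, where $U_<$ consists of the modes with $\lambda\le N^{4/5}$, and expand $|U|^2U$. In each quadruple, $\gamma_4$ denotes the mode of $w_\alpha$.

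The term $|U_<|^2U_<$ contributes nothing, because its spatial frequencies are too small.

### 4.4. Contribution of $|U_<|^2U_>$

The function $|U_<|^2|w_\alpha|^2$ is real, so we may replace $U_>$ by $U_>-w_\alpha$. The mode of $U_>-w_\alpha$ and the mode $\gamma_4$ then lie on opposite sides of the boundary of the ball. Their spatial frequencies differ by at most $2N^{4/5}$. Hence both satisfy
$$
\tfrac13N^{9/10}\le|\zeta(\gamma)-z_\alpha|\le3N^{9/10}.
$$

A word for such a mode contains a main letter with $N_g\ge N^{1-o(1)}$. The value of $\zeta$ on this letter either equals $z_\alpha$ or is at distance at least $N/4$ from it. In both cases the rest of the word has $|\zeta|\ge\frac13N^{9/10}$. So it contains a second main letter with $N_g\ge N^{9/10-o(1)}$.

Applying (F2) to both modes gives
$$e^{-X}\le N^{-\frac23\cdot\frac{19}{5}+o(1)}\le N^{-5/2},$$
which is acceptable.

### 4.5. Contribution of $U_<^2\overline{U_>}$

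Here $n(\gamma_2)+n(\gamma_4)=O(N^{4/5})$ and $T(\gamma_2)+T(\gamma_4)=O(N^{8/5})$. Therefore
$$\Omega(\gamma_2)+\Omega(\gamma_4)\le-N^2 .$$
One of the two modes has $|\Omega|\ge N^2/2$. By Lemma 2.1(a) it lies in $\mathcal S$, so $G\lesssim N^{-4/3}$. Also $e^{-X}\le j^CB_j^2$ by (F2). The contribution is at most $N^{-8/3+o(1)}$, which is acceptable.

### 4.6. Contribution of the terms with at least two factors $U_>$

Call a main letter *big* if $N_g>N^{7/10}$. The word for $\gamma_4$ contains a main letter with $N_g\ge N^{1-o(1)}$. The word for each mode of $U_>$ contains one with $N_g\ge N^{4/5-o(1)}$. If there are at least four big letters in all, then
$$
e^{-X}\le N^{-\frac23\left(1+\frac45+\frac45+\frac7{10}\right)+o(1)}=N^{-11/5+o(1)},
$$
which is acceptable. This disposes of $|U_>|^2U_>$.

We are left with quadruples that have one mode in $U_<$ and exactly one big letter in each of the other three words.

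By (F1), the sums of $\zeta$ and of $\xi$ over the three big letters are $O(j^2N^{7/10})$ and $O(j^2N^{7/5})$ respectively. Let $g_*$ be the smallest generation of a big letter. These sums are divisible by $(1+i)^{g_*}$ and $2^{g_*}$, and $N_{g_*}\ge N^{4/5-o(1)}$. So both sums vanish.

Three signed powers of two can sum to zero only if two of them are equal and the third is minus twice their common value. The vanishing of the sum of $\zeta$ then shows that the three sites are a site $\eta$ and its two parents. Thus the big letters sum to $\pm h_\eta$. Since one of them comes from $\gamma_4$, we have $j(\eta)\ge j-C\log j$.

By (F1), the other high letters sum to $\mp h_\eta$. None of them is big, so one of them is a harmonic letter of generation at least $j(\eta)$. Consequently
$$
e^{-X}\le j^CB_j^3H_j=j^C2^{-j}.
$$
If any of the three modes outside $U_<$ lies in $\mathcal S$, then (F3) makes the contribution $o(2^{-j}\delta_j)$.

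### 4.7. End of proof

In the remaining case, the three modes outside $U_<$ lie in main cosets. Suppose one of them lies in the coset of $\beta$. Comparing $\xi$ and $\zeta$ by Lemma 2.1(a) shows that the big letter in its word is $e_\beta$. For $\gamma_4$ we have $\beta=\alpha$. There are two possibilities.

- The mode of $U_<$ is $\gamma_2$. Then $\gamma_1$ and $\gamma_3$ belong to the cosets of the parents of $\alpha$, and $\gamma_2\in h_\alpha+Z_j$.
- The mode of $U_<$ is $\gamma_1$ or $\gamma_3$. Then the other two of $\gamma_1,\gamma_2,\gamma_3$ belong to the cosets of a child $\eta$ of $\alpha$ and of the second parent of $\eta$. The mode of $U_<$ lies in $h_\eta+Z_{j+1}$.

Conversely, all quadruples of these two types occur in the expansion. Since the harmonics have coefficients $-ic_\eta$, their total contribution is exactly
$$
\Pi_j^*\Big(2c_\alpha b_\alpha b_{\alpha'}b_{\alpha''}-\sum_\eta2c_\eta b_\eta b_{\eta'}b_{\eta''}\Big).
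$$
By the definitions of $b$ and $c$,
$$
2c_\eta b_\eta b_{\eta'}b_{\eta''}=2^{-j(\eta)}y_\eta(1+s_\eta)(1+s_{\eta'})(1+s_{\eta''}),
$$
and the same formula holds for $\alpha$. So the contribution equals
$$2^{-j}\Big(y_\alpha-\frac12\sum_\eta\Pi_j^*y_\eta\Big)+O(2^{-j}\delta_j).$$
Together with (4.1), this proves (3.3). ∎

## 5. The threshold and the inviscid limit

### 5.1. Proof of Theorem 1.2

Fix $N\ge1$ and let $m(n)=\min(|n|^2,N^2)$. For quadruples with $n_1-n_2+n_3-n_4=0$, put
$$
\omega=|n_1|^2-|n_2|^2+|n_3|^2-|n_4|^2,\qquad \tilde\omega=m(n_1)-m(n_2)+m(n_3)-m(n_4).
$$
Let $\Phi=\tilde\omega/\omega$ if $\omega\ne0$, and $\Phi=1$ otherwise. Write $Y=\widehat u(n_1)\overline{\widehat u(n_2)}\widehat u(n_3)\overline{\widehat u(n_4)}$ and define
$$
E_N=\frac12\sum_n m(n)|\widehat u(n)|^2+\frac14\sum\Phi\,Y .
$$

Let $L_1\ge L_2\ge L_3$ be the three largest of the $|n_i|$, so that $L_1\le3L_2$. We claim that
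$$|\tilde\omega|\lesssim|\omega|+\min(N,L_3)^2 .$$
We always have $|\tilde\omega|\le2N^2$. If the two largest frequencies enter with opposite signs, the claim follows because $m$ is a Lipschitz function of $|n|^2$. If they enter with the same sign, it follows from $L_1^2\le|\omega|+2L_3^2$.

Moreover, $\tilde\omega=\omega$ unless $L_1>N$. Since $\omega$ is an integer, we conclude that
$$
|\Phi-1|+|\tilde\omega|\mathbf 1_{\omega=0}\lesssim\big(1+\min(N,L_3)^2\big)\mathbf 1_{L_1>N}\lesssim N^{2-3\sigma}\prod_{i=1}^4\langle n_i\rangle^\sigma. \tag{5.1}
$$
Also $|\Phi|\lesssim N^2$, so $|E_N|\lesssim N^2$. We now differentiate $E_N$ term by term. The resulting series converge absolutely.

- *Quartic terms.* They sum to $\frac14\sum(\Phi\omega-\tilde\omega)\,\mathrm{Im}\,Y=-\frac14\sum_{\omega=0}\tilde\omega\,\mathrm{Im}\,Y$. By (5.1) this is $O(N^{2-3\sigma})$.
- *Sextic terms.* They vanish if $\Phi$ is replaced by $1$. Since $A^\sigma$ is an algebra, (5.1) bounds them by $O(N^{2-3\sigma})$.
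- *Terms containing $f$.* They equal $\mathcal W(u,f)$ if $m$ is replaced by $|n|^2$ and $\Phi$ by $1$. The error is $O(N^{-\sigma}+N^{2-3\sigma})=O(N^{2-3\sigma})$.
- *Viscous terms.* They are $O(\nu N^2\|\nabla u\|_{L^2}^2)$, by $L_1\le3L_2$ and the Cauchy–Schwarz inequality.

Integrating in time, we get
$$
\Big|\frac1T\int_0^T\mathcal W\,dt\Big|\lesssim\frac{N^2}{T}+N^{2-3\sigma}+\frac{N^2}{T}\int_0^T\nu\|\nabla u\|_{L^2}^2\,dt. \tag{5.2}
$$
For $\nu=0$, let $T\to\infty$ and then $N\to\infty$. This proves (2).

For $\nu>0$, let $d$ be the upper limit in (1). By (1.2) and $E\ge0$,
$$d\le\limsup_{T\to\infty}\frac1T\int_0^T\mathcal W\,dt\lesssim1 .$$
Since $\|\nabla u\|_{L^2}^2\le\|u\|_{L^2}\|\Delta u\|_{L^2}$, the last term in (5.2) has upper limit $O(N^2\sqrt\nu)$. Hence $d\lesssim N^{2-3\sigma}+N^2\sqrt\nu$. Choosing $N=\nu^{-1/(6\sigma)}$ proves (1). ∎

### 5.2. Proof of Corollary 1.3

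Take the solutions of Theorem 1.1. Each $u_\nu$ has energy bounded in time, because $U$ is a trigonometric polynomial. By properties (2) and (3),
$$\nu\|\nabla u_\nu\|_{L^2}^2\le\nu\|u_\nu\|_{L^2}\|\Delta u_\nu\|_{L^2}\lesssim\sqrt\nu ,$$
so the last term of (1.2) is $O(\sqrt\nu)$. Therefore every limit point of the time averages of $\mathcal W(u_\nu,f_\nu)$ equals $\varepsilon+o(1)$ as $\nu\to0$.

By the equation, each Fourier coefficient of $u_\nu$ is Lipschitz in time, uniformly in $\nu$. By properties (1) and (2) and the Arzelà–Ascoli theorem, the time translates of the pairs $(u_\nu,f_\nu)$ lie in a compact translation-invariant subset of
$$C_{\rm loc}(\mathbb R;A^0)\times C^\infty_{\rm loc}(\mathbb R\times\mathbb T^2).$$
The functional $\mathcal W$, evaluated at time zero, is continuous on this set.

Averaging over translates gives invariant probability measures $\mathfrak m_\nu$ with $\int\mathcal W\,d\mathfrak m_\nu\to\varepsilon$. Let $\mathfrak m$ be a weak limit along a sequence $\nu\to0$. It is invariant and satisfies $\int\mathcal W\,d\mathfrak m=\varepsilon$. It is supported on solutions of (1.1) with $\nu=0$ that obey the bounds (1) and (2).

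By Birkhoff's ergodic theorem, there is such a solution with $\langle\mathcal W(u,f)\rangle_t\ge\varepsilon$ for which all the averages $\langle\mathcal W(u_{\le N},f_{\le N})\rangle_t$ exist. Since $E(u_{\le N})$ is bounded in time,
$$\langle\mathrm{Flux}_N\rangle_t=\langle\mathcal W(u_{\le N},f_{\le N})\rangle_t .$$
Finally, $\mathcal W(u_{\le N},f_{\le N})\to\mathcal W(u,f)$ uniformly in $t$ as $N\to\infty$. ∎
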